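\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lea}{\lessapprox}
\newcommand{\sums}{\sideset{}{^\ast}\sum}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
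\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{On Gaussian primes in sets of square-root size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11N32 primary, 11N35, 11N36 secondary}

\begin{abstract}
We prove the expected asymptotic formula for primes $a^2+b^2\leq X$ with $b\in B$, for every set $B\subseteq[1,X^{1/2}]$ of at least $X^{1/4+\eps}$ integers that is not concentrated on the multiples of a large integer. Merikoski obtained this for $|B|\geq X^{2/5+\eps}$. With no hypothesis on divisibility we prove a quasi-explicit formula, with a power-saving error term, for all but $O(X^{1/4+\eps})$ individual values of $b$. The exponent $1/4$ is that of the set of squares. The main new ingredient is an independence property of the ratios $b_2/b_1$ in residue classes, which holds above this size and fails for the squares.
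\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
How thin may a set $B$ be if we are still to find primes $a^2+b^2$ with $b\in B$? Conjecturally one element is enough. For $1\leq b\leq X^{1/2}$ let
\[
S(b):=\sum_{\substack{a\in\ZZ\\ a^2+b^2\leq X}}\Lambda(a^2+b^2),\qquad \Sg(b):=\prod_{p\nmid b}\Big(1-\frac{\chi_4(p)}{p-1}\Big),
\]
where $\chi_4$ is the non-principal character modulo $4$. The Hardy--Littlewood heuristic predicts that $S(b)$ is close to $2\Sg(b)\sqrt{X-b^2}$, and this is open for every fixed $b$.

Fouvry and Iwaniec \cite{FoI} confirmed the prediction on average over any set of density $(\log X)^{-C}$. Friedlander and Iwaniec \cite{FI} did so for the squares, a set of size $X^{1/4}$, and other special thin sets were treated in \cite{HBL,Li,Mpoly,Pratt}. General sets whose density is a negative power of $X$ were first reached by Merikoski \cite{M}. For $B\subseteq[\eta X^{1/2},(1-\eta)X^{1/2}]$ with $|B|\geq X^{2/5+\eps}$ he proved a quasi-explicit formula involving zeros of Hecke $L$-functions. He deduced an asymptotic formula when $B$ is not concentrated on the multiples of a large integer, and the existence of primes for every $B$ with $|B|\geq X^{1/2-\delta}$, for some small $\delta>0$. His Type II range becomes empty at $|B|=X^{1/3}$ even under optimistic assumptions \cite[Remark 8.1]{M}.

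We lower the exponent from $2/5$ to $1/4$, and we allow $b$ to be small.

\begin{theorem}\label{asymp}
For $\eps,A>0$ there is $C>0$ such that the following holds for every $A'>0$. Let $\lambda_b$ be complex numbers, supported on $1\leq b\leq X^{1/2}$, with
\[
|\lambda_b|\leq1,\qquad \sum_b|\lambda_b|\geq X^{1/4+\eps}.
\]
Suppose that
\begin{equation}\label{nonconc}
\sum_{q\mid b}|\lambda_b|\leq(\log X)^{-C}\sum_b|\lambda_b|\qquad\text{for all } q>(\log X)^{A'}.
\end{equation}
Then
\[
\sum_{a^2+b^2\leq X}\lambda_b\Lambda(a^2+b^2)=\sum_{a^2+b^2\leq X}\lambda_b\Sg(b)+O_{\eps,A,A'}\Big(\frac{X^{1/2}}{(\log X)^{A}}\sum_b|\lambda_b|\Big).
\]
\end{theorem}

Condition \eqref{nonconc} is the one imposed in \cite[Theorem 1.3]{M}. We have written the main term as in \cite{FoI}.

\begin{cor}
There are infinitely many primes $a^2+b^2$ with $b\in B$ in each of the following cases.
\begin{enumerate}
\item[(i)] $B$ is any set of primes with $|B\cap[1,Y]|\geq Y^{1/2+\eps}$ for arbitrarily large $Y$.
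\item[(ii)] $B$ consists of the positive integers whose digits in base $g$ lie in a given set $\mathcal D$ with $|\mathcal D|>\sqrt g$. In particular, any four decimal digits suffice.
\end{enumerate}
\end{cor}
\begin{proof}
Apply Theorem \ref{asymp} to $B\cap[1,Y]$ with $X=4Y^2$. Proper prime powers are negligible by \eqref{smoothing} below. In case (i), condition \eqref{nonconc} is clear. In case (ii), let $g^j\leq q<g^{j+1}$. Each interval $[hg^j,(h+1)g^j)$ contains at most one multiple of $q$, and only $O(1+|\mathcal D|^{-j}|B\cap[1,Y]|)$ of these intervals meet $B\cap[1,Y]$.
\end{proof}

Theorem \ref{asymp} follows from a statement about individual $b$.

\begin{theorem}\label{individual}
For $\eps,A>0$ there is $C>0$ such that for each large $X$ there is a set $\mathcal Q$ of at most $(\log X)^C$ positive integers with the following properties. For any fixed $A'$, every element of $\mathcal Q$ exceeds $(\log X)^{A'}$ once $X$ is large enough. Among the integers $1\leq b\leq X^{1/2}$ with no divisor in $\mathcal Q$, all but $O_\eps(X^{1/4+\eps})$ satisfy
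\begin{equation}\label{HL}
S(b)=2\Sg(b)\sqrt{X-b^2}+O_{\eps,A}\big(X^{1/2}(\log X)^{-A}\big).
\end{equation}
\end{theorem}

The set $\mathcal Q$ is built from hypothetical zeros very close to $\Re s=1$, through the quasi-explicit formula of Theorem \ref{explicit}. In the notation of Section \ref{heckesection} we have the following.

\begin{theorem}\label{zerofreethm}
For $\eps,A>0$ there is $C>0$ with the following property. If the functions $L(s,\chi\xi_k)$ with $f_\chi,|k|\leq X$ do not vanish for
\[
\Re s>1-C\frac{\log\log X}{\log X},\qquad|\Im s|\leq X,
\]
then \eqref{HL} holds for all but $O_\eps(X^{1/4+\eps})$ integers $1\leq b\leq X^{1/2}$, and Theorem \ref{asymp} holds without \eqref{nonconc}. If they have no zeros in a fixed half-plane $\Re s>\sigma_0$ with $\sigma_0<1$, the error term in \eqref{HL} may be taken to be $O(X^{1/2-c})$ with $c=c(\eps,\sigma_0)>0$.
\end{theorem}

For a lower bound only very large moduli matter. The next theorem assumes that there are no Siegel zeros, that is, that for some $c>0$ no real primitive Dirichlet character of conductor $q>1$ has a real zero of its $L$-function in $(1-c/\log q,1)$. This follows from the recent preprint \cite{OAI}, according to which no Dirichlet $L$-function vanishes for $\Re s>7/8$. None of our other results uses this assumption.

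\begin{theorem}\label{lower}
Assume that there are no Siegel zeros. There is $\delta>0$ such that for each $\eps>0$ there is $C>0$ with the following property. Let $\kappa>0$ be fixed, let $X$ be large, and let $B\subseteq[\kappa X^{1/2},(1-\kappa)X^{1/2}]\cap\ZZ$ satisfy $|B|\geq X^{1/4+\eps}$. If no integer $q\geq X^\delta$ divides more than $|B|(\log X)^{-C}$ elements of $B$, then
\[
\sum_{b\in B}S(b)\gg_\kappa X^{1/2}\sum_{b\in B}\Sg(b).
\]
\end{theorem}

For $|B|\geq X^{1/2-\delta/2}$ the divisibility condition is automatic, and we are in the situation of \cite[Theorem 1.2]{M}.

\begin{remark}
We have not been able to go below the exponent $1/4$, so the theorem of \cite{FI} is not contained in ours. The obstruction is that our Type II estimate allows arbitrary coefficients. A ratio of squares is always a quadratic residue, so Proposition \ref{key} is false for the squares. Moreover, let $u_1,u_2\equiv1\ (4)$ be positive and let $u_1v_2-u_2v_1$ be a square coprime to $u_1u_2$. Then quadratic reciprocity gives $(\frac{v_1}{u_1})(\frac{v_2}{u_2})=1$. Thus the Jacobi--Kubota symbols of \cite{FI} give a bilinear form over the squares with no cancellation. The square-root threshold is also the one at which the inverse problem for the large sieve arises \cite{GH}.
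\end{remark}

\begin{remark}
We have also not removed $\mathcal Q$ unconditionally. Taking $B\subseteq q\ZZ$, one sees that this would give an asymptotic formula for primes $x^2+q^2y^2\leq X$ as soon as $X\geq q^{4+\eps}$. Theorem \ref{zerofreethm} involves Hecke characters of infinite order. As far as we know, these are not covered by the zero-free half-planes of \cite{Liu,OAI}.
\end{remark}

\subsection{Overview of the proof}
Suppose that no large integer divides many elements of $B$. After Vaughan's identity, the task is to understand
\[
\sum_{|w|^2\sim M}\sum_{|z|^2\sim N}\alpha_w\beta_z\mathbf 1_B(\Im(\overline wz)),\qquad MN\asymp X,\quad X^{1/4}\leq N\leq X^{1/2}.
\]
As in \cite{FI,HBL,M}, Cauchy--Schwarz in $w$ leads to the congruence $b_2\equiv ab_1\ (d)$, where $d=\Im(\overline{z_1}z_2)\ll N$ and $z_2\equiv az_1\ (d)$. The pair $(d,a)$ essentially determines $(z_1,z_2)$. It is therefore enough to know the distribution of $b_2/b_1$ modulo most $d$, in the $\ell^1$ sense.

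The large sieve handles characters with conductor between $X^{1/2}/|B|$ and $|B|$, as in \cite{M}. Applied to fourth moments it also handles conductors between $X/|B|^2$ and $|B|^2$. When $|B|$ is near $X^{1/4}$, these two windows are very narrow and there is a wide gap between them.

To cross the gap, we apply Cauchy--Schwarz so as to force $d=p_1\cdots p_jt$, with small primes $p_i$ and $t\leq X^{1/4}$. Then we show that the class of $b_2/b_1$ modulo $d$ carries almost no information about its class modulo a further small prime $p$ (Proposition \ref{key}). If it did, we could multiply the biases for several primes and move the modulus into the second window. The product may have components of much smaller conductor. The key observation is that these are averages of biases of the same kind with a smaller $d$, so that induction applies.

This removes the primes $p_i$ one at a time. The modulus $t$ is handled by high moments. The outcome is that $\mathbf 1_B$ can be replaced, with a power saving, by its major arc approximation. We count primes against this approximation by zero density estimates, in the manner of Gallagher \cite{Ga} and Montgomery and Vaughan \cite{MV}.

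The shape of the quasi-explicit formula, and the localization of $B$ to a short interval, are taken from \cite{M}. Inserting auxiliary moduli before Cauchy--Schwarz is a familiar device, see for instance \cite{DFI}. Auxiliary primes are also used in a different bilinear problem in \cite{JLL}.

\subsection{Notations and conventions}
\begin{itemize}
\item $X$ is large, $\LL=\log X$, $\ee(x)=\exp(2\pi ix)$, and $n\sim N$ means $N<n\leq2N$.
\item $U\lea V$ means $|U|\ll_\kappa X^\kappa V$ for every $\kappa>0$.
\item $c,C$ are positive constants that may change from line to line. They, and the implied constants, may depend on $\eps$.
\item A star restricts a sum or maximum to reduced residues or to primitive characters. We write $c_r(n)=\sum^\ast_{h\,(r)}\ee(hn/r)$.
\item $w,z$ are Gaussian integers and $\det(w,z)=\Im(\overline wz)$. We call $z$ \emph{primitive} if no rational integer greater than $1$ divides it.
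\item $\n$ is a non-zero ideal of $\ZZ[i]$, of norm $\N\n$. We write $\Lambda_{\ZZ[i]}$ and $\varphi_{\ZZ[i]}$ for the von Mangoldt and Euler functions of $\ZZ[i]$.
\item For a sequence $\lambda$ on $\ZZ$ we put $\lambda_x=0$ if $x\notin\ZZ$, and
\[
\widehat\lambda(\theta)=\sum_n\lambda_n\ee(\theta n),\qquad\lambda(\chi)=\sum_n\lambda_n\chi(n),\qquad\lambda^{(e)}_n=\lambda_{en}.
\]
\end{itemize}

\section{Lemmas}
\subsection{Elementary estimates}
For $1\leq n,D\leq X^{O(1)}$ the divisor bound gives
\begin{equation}\label{gcd}
\sum_{d\leq D}(n,d)\lea D,\qquad\sum_{d\leq D}\frac{(n,d)}d\lea1.
\end{equation}
Applied to $\overline wz$, it gives for $1\leq Z\leq X^{O(1)}$ and any $h$
\begin{equation}\label{detcount}
|\{(w,z):0<|wz|\leq Z,\ \det(w,z)=h\}|\lea Z.
\end{equation}

Let $z_1,z_2$ be primitive and $d\neq0$. Then $d\mid\det(z_1,z_2)$ if and only if $z_2\equiv az_1\ (d)$ for some $a\in(\ZZ/d\ZZ)^\times$, and this $a$ is unique. (Use $\mathrm{SL}_2(\ZZ)$ to reduce to $z_1=1$.) In this case we say that $z_1,z_2$ lie in the same \emph{class} modulo $d$. The classes are the points of $\mathbb P^1(\ZZ/d\ZZ)$, so a class modulo $q$ splits into at most $m\prod_{p\mid m}(1+1/p)$ classes modulo $qm$.

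\begin{lemma}\label{bases}
A lattice of covolume $V$ in $\RR^2$ has $O(U_1U_2/V)$ bases contained in $[-U_1,U_1]\times[-U_2,U_2]$.
\end{lemma}
\begin{proof}
By rescaling we may take $U_1=U_2=1$. Suppose the square contains a basis. The translates of the parallelogram it spans, by the lattice points of the square, have disjoint interiors and lie in $[-3,3]^2$. So the square contains at most $36/V$ lattice points. If $v$ is the longer vector of a basis, the other is determined up to sign and multiples of $v$, which leaves $O(1)$ choices.
\end{proof}

\begin{lemma}\label{osc}
Let $G$ be a function on $[-X^{1/2},X^{1/2}]$ whose supremum and total variation are $O(1)$. For $y\geq1$, $\beta\leq1$, $\gamma\in\RR$ and $k\in\ZZ$,
\[
\int G(x)\exp(-ik\arg(x+iy))(x^2+y^2)^{\beta-1+i\gamma}dx\ll X^{1/2}V^{-1/2},
\]
where $V=1+|\gamma|+|k|yX^{-1/2}$.
\end{lemma}
\begin{proof}
We may assume that $V$ is large. The phase has derivative $(ky+2\gamma x)/(x^2+y^2)$, which is monotone on $O(1)$ intervals. The set of $|x|\leq X^{1/2}$ with $|ky+2\gamma x|\leq(VX)^{1/2}$ is empty if $|\gamma|\leq V/10$, and otherwise has measure $O(X^{1/2}V^{-1/2})$. Elsewhere the derivative is at least $V^{1/2}X^{-1/2}$ in absolute value, and the first derivative test applies.
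\end{proof}

\subsection{The large sieve}
We use the following form of \cite[Theorem 7.13]{IK}.
\begin{lemma}\label{largesieve}
For any complex numbers $\gamma_n$,
\[
\sum_{f\leq D}\ \sums_{\chi\,(f)}\Big|\sum_{n\leq N}\gamma_n\chi(n)\Big|^2\ll(D^2+N)\sum_n|\gamma_n|^2.
\]
\end{lemma}

\subsection{Zeros of Hecke $L$-functions}\label{heckesection}
In the rest of this section, and in Sections \ref{setup} and \ref{explicitsection}--\ref{lowersection}, $\chi$ denotes a primitive Dirichlet character of $\ZZ[i]$. We let $f_\chi$ be the least positive rational integer divisible by its conductor. Put $\xi_k(z)=(z/|z|)^k$. If $\psi=\chi\xi_k$ satisfies $\psi(i)=1$, then it is a Hecke character, and $L(s,\psi)=\sum_\n\psi(\n)\N\n^{-s}$. We write $\rho=\beta+i\gamma$ for the non-trivial zeros, counted with multiplicity.

We use the following standard facts \cite[Chapter 5]{IK}. There are $O(\log(f_\chi(2+|k|+|t|)))$ zeros with $|\gamma-t|\leq1$, and the same bound holds for $L'/L(-1/4+it,\psi)$. If $f_\chi\mid f$ and $\kappa>0$, then
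\begin{equation}\label{convex}
L(\sigma+it,\psi)\ll_\kappa\big(f(1+|k|+|t|)\big)^{1+\kappa}\qquad(0\leq\sigma\leq1/2),
\end{equation}
also when Euler factors at primes dividing $f$ are removed.

\begin{lemma}[Zero-free region]\label{zfr}
There is an absolute $c>0$ such that, with $V=100+|k|+|t|$, the function $L(\sigma+it,\chi\xi_k)$ has no zeros in
\[
\sigma>1-\frac{c}{\log 2f_\chi+(\log V)^{2/3}(\log\log V)^{1/3}},
\]
except possibly a real zero $\beta$ when $k=0$ and $\chi$ is quadratic. Such a $\beta$ is a zero of the $L$-function of a real Dirichlet character of $\ZZ$ of conductor $(2f_\chi)^{O(1)}$, and so $1-\beta\gg_\kappa f_\chi^{-\kappa}$ for every $\kappa>0$.
\end{lemma}
\begin{proof}
The region is due to Coleman \cite{Co}. An exceptional $\beta$ is a zero of the zeta function of a quartic field of discriminant $O(f_\chi^2)$. For small $c$ it is then a zero of the zeta function of a quadratic subfield, by Stark \cite[Lemma 8]{St}. The last bound is Siegel's theorem.
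\end{proof}

The next lemma is \cite[Lemma 2.13]{M}; see also \cite{BTZ}. We need it only for Theorem \ref{lower}.

\begin{lemma}[Log-free density estimate]\label{logfree}
There is an absolute $C_0$ such that, for $U\geq2$ and $1/2\leq\sigma\leq1$, the functions $L(s,\chi\xi_k)$ with $f_\chi,|k|\leq U$ have $O(U^{C_0(1-\sigma)})$ zeros with $\beta\geq\sigma$ and $|\gamma|\leq U$.
\end{lemma}

We also need a density estimate with a good exponent for a thin family. Let $\X(q,r)$ be the set of $\chi$ such that $f_\chi\mid qr$ and $\chi(h)=1$ for all rational integers $h\equiv1\ (r)$ coprime to $qr$. These are the characters of the quotient of $(\ZZ[i]/qr\ZZ[i])^\times$ by a subgroup of order at least $\varphi(q)$. Hence $|\X(q,r)|\lea qr^2$ for $q\leq X^{O(1)}$.

\begin{lemma}\label{density}
Let $0<\kappa<1/10$, $X^{1/5}\leq Q\leq X^4$ and $T\geq1$. For a set $\F$ of Hecke characters, let $N(\sigma)$ count the zeros of their $L$-functions with $\beta\geq\sigma$ and $|\gamma|\leq T$.
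\begin{enumerate}
\item[(a)] Suppose that $[f_\chi,f_{\chi'}](|k|+|k'|+T)\leq Q$ for all $\chi\xi_k,\chi'\xi_{k'}\in\F$. Then
\[
N(\sigma)\ll_\kappa\LL^{O_\kappa(1)}Q^{(4+10\kappa)(1-\sigma)}\qquad(1-\kappa/4\leq\sigma\leq1).
\]
\item[(b)] Suppose that $\F$ consists of the $\chi\xi_k$ with $\chi\in\X(q,r)$ and $|k|\leq k_0$, where $k_0\geq1$ and $qr(2k_0+T)\leq Q$. Then
\[
N(\sigma)\lea r^2T^2Q^{(4+10\kappa)(1-\sigma)}\qquad(1/2\leq\sigma\leq1).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We follow the classical zero detection method \cite[Chapter 12]{Mo}. In case (b), all sums over ideals, including the $L$-series, are restricted to ideals coprime to $qr$. We set aside the $O(\LL^3)$ zeros of the trivial character with $|\gamma|\leq\LL^2$.

Let $Z=Q^{2+4\kappa}$, let $M(s)=\sum_{\N\n\leq Q^\kappa}\mu(\n)\psi(\n)\N\n^{-s}$, and write $L(s,\psi)M(s)=\sum_\n a_\n\psi(\n)\N\n^{-s}$. Here $a_{(1)}=1$ and $a_\n=0$ for $1<\N\n\leq Q^\kappa$. For a zero $\rho$ with $\beta\geq1/2$,
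\[
\sum_\n a_\n\psi(\n)\N\n^{-\rho}\exp(-\N\n/Z)=\frac1{2\pi i}\int_{(2)}L(\rho+s,\psi)M(\rho+s)\Gamma(s)Z^sds.
\]
Move the line to $\Re s=-1/2$. There is no pole at $0$, and a pole at $1-\rho$ has negligible residue. By \eqref{convex} the new integral is $\lea Q^{1+\kappa}Z^{-1/2}=Q^{-\kappa}$. So some block $\N\n\sim N_0$ of the left side, with $Q^\kappa\leq N_0\leq Z\LL^2$, is $\gg1/\LL$. At the cost of a factor $O(\LL)$ we fix $N_0$.

Let $j$ be least with $N:=N_0^j\geq Q^{1+\kappa}$. Then $j\ll_\kappa1$ and $N\leq Q^{2+5\kappa}$. The $j$th power of the block gives
\[
D(s,\psi)=\sum_{N<\N\n\leq2^jN}d_\n\psi(\n)(\N\n/N)^{-s},\qquad|D(\rho,\psi)|\gg N^\sigma\LL^{-j},
\]
where $|d_\n|\leq\tau_{2j}(\n)$ and $d_\n$ is independent of $\psi$ and $\rho$.

(a) Losing another factor $O(\LL)$, we keep $J$ zeros such that those of any one character have ordinates at least $1$ apart. Let $V$ be smooth, non-negative, compactly supported in $(0,\infty)$, and equal to $1$ on $[1,2^j]$. Mellin inversion and \eqref{convex} on the line $\Re s=0$ give
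\[
\sum_\n\psi(\n)\overline{\psi'}(\n)\Big(\frac{\N\n}N\Big)^{-\rho-\overline{\rho'}}V\Big(\frac{\N\n}N\Big)\ll\frac{N\mathbf 1_{\psi=\psi'}}{1+|\gamma-\gamma'|^2}+Q^{1+\kappa/4}.
\]
The Hal\'asz--Montgomery inequality $\sum_i|\langle d,v_i\rangle|^2\leq\|d\|^2\max_i\sum_{i'}|\langle v_i,v_{i'}\rangle|$ therefore yields
\[
JN^{2\sigma}\ll\LL^{O_\kappa(1)}N\big(N+JQ^{1+\kappa/4}\big).
\]
Since $N^{2\sigma-1}\geq Q^{(1+\kappa)(1-\kappa/2)}\geq Q^{1+\kappa/3}$, the second term can be absorbed on the left. Thus $J\ll\LL^{O_\kappa(1)}N^{2-2\sigma}$.

(b) We claim that $\sum_{\psi\in\F}|D(s,\psi)|^2\lea r^2N^2$ for $-1\leq\Re s\leq2$. Write $D$ as a sum over generators $z$ and extend the sum over $\psi$ to all pairs $(\chi,k)$. Majorize $\mathbf 1_{|k|\leq k_0}$ by a non-negative function whose Fourier series is $O(k_0)$ and is supported on angles at most $1/k_0$. By orthogonality, only pairs $z,z'$ with $q\mid\det(z,z')$ and $\det(z,z')\ll N/k_0$ remain. By \eqref{detcount} they contribute $\lea qr^2k_0\cdot N(1+N/(qk_0))\ll r^2N^2$, as claimed.

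Now $|D(\rho,\psi)|^2$ is at most the mean of $|D(s,\psi)|^2$ over the disc $|s-\rho|\leq1$. So $\lea Tr^2N^{2-2\sigma}$ characters have a detected zero, and each character has $\lea T$ zeros.
\end{proof}

\subsection{Character sums}
Let $\m(\chi,b)$ be the average of $\overline\chi(a+ib)$ over the residues $a\ (f_\chi)$ with $(a^2+b^2,f_\chi)=1$. For a positive integer $v$ divisible by $f_\chi$, put
\[
C_v(\chi,b):=\frac1{\varphi_{\ZZ[i]}(v)}\sum_{z\in(\ZZ[i]/v\ZZ[i])^\times}\overline\chi(z)c_v(\Im z-b),
\]
and put $C_v(\chi,b)=0$ if $f_\chi\nmid v$.

\begin{lemma}\label{local}
Let $f=f_\chi\leq X$ and $1\leq b\leq X$. Then
\begin{equation}\label{localsum}
\frac4\pi\sum_vC_v(\chi,b)=\Sg(b)\m(\chi,b),\qquad\sum_v|C_v(\chi,b)|\ll\LL\Big(\frac{(f,b)}f\Big)^{1/2},
\end{equation}
and $\sum_{v>fL}|C_v(\chi,b)|\lea L^{-1/2}$ for $L\geq1$. If $q\mid b$, $v\mid qr$ and $C_v(\chi,b)\neq0$, then $\chi\in\X(q,r)$.
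\end{lemma}
\begin{proof}
Let $\nu(p)$ be the number of roots of $a^2+b^2$ modulo $p$, and put
\[
\mathfrak s_p=\frac{1-\nu(p)/p}{(1-1/p)(1-\chi_4(p)/p)}.
\]
Then $|\mathfrak s_p-1|\leq4(p,b)/p^2$, and $\frac4\pi\prod_p\mathfrak s_p=\Sg(b)$ because $L(1,\chi_4)=\pi/4$.

By the Chinese remainder theorem $C_v$ and $\m$ factor over the $p$-components $\chi_p$ of $\chi$. Let $p^{j_0}\|f$. Since $\sum_{j\leq J}c_{p^j}(n)=p^J\mathbf 1_{p^J\mid n}$, we have
\[
\sum_{j_0\leq j\leq J}C_{p^j}(\chi_p,b)=\mathfrak s_p\,\m(\chi_p,b)\qquad\text{for every }J\geq\max(1,j_0).
\]
Hence $C_v(\chi,b)=0$ unless $v=f\ell$ with $\ell$ square-free and coprime to $f$, and then
\[
C_{f\ell}(\chi,b)=C_f(\chi,b)\prod_{p\mid\ell}(\mathfrak s_p-1),\qquad C_f(\chi,b)=\m(\chi,b)\prod_{p\mid f}\mathfrak s_p.
\]
This gives the identity in \eqref{localsum}. Opening the Ramanujan sum gives
\[
C_f(\chi,b)=\frac1{\varphi_{\ZZ[i]}(f)}\Big(\sums_{z\,(f)}\overline\chi(z)\ee(\Im z/f)\Big)\Big(\sums_{h\,(f)}\chi(h)\ee(-hb/f)\Big).
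\]
The absolute value of either bracket is unchanged when its additive character is dilated by a unit. By Parseval, the first is therefore at most $f$, and the second is at most $(f\varphi(f)/\varphi(f/(f,b)))^{1/2}\leq(f\,(f,b))^{1/2}$. Both upper bounds follow, the one for the tail after inserting the factor $(\ell/L)^{1/2}$.

Finally, let $h\equiv1\ (r)$ be coprime to $qr$. Then $\Im(hz)-b\equiv h(\Im z-b)\ (qr)$, so the substitution $z\mapsto hz$ gives $C_v(\chi,b)=\overline\chi(h)C_v(\chi,b)$.
\end{proof}

\section{Set-up and statement of the quasi-explicit formula}\label{setup}
Let $\Z(\vartheta)$ be the multiset of triples $(\chi,k,\rho)$ with
\[
L(\rho,\chi\xi_k)=0,\qquad f_\chi,|k|,|\gamma|\leq X,\qquad\beta>1-\vartheta.
\]
By Lemma \ref{density}(a) with $Q=3X^3$ and $\kappa=1/100$,
\begin{equation}\label{zerocount}
|\Z(\vartheta)|\ll X^{13\vartheta}\LL^C\qquad(0\leq\vartheta\leq1/400).
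\end{equation}
Put
\[
J(b;k,s):=\int_{x^2+b^2\leq X}\overline{\xi_k}(x+ib)(x^2+b^2)^{s-1}dx,
\]
so that $J(b;0,1)=2\sqrt{X-b^2}$, and define $E(b)$ by
\begin{equation}\label{formula}
S(b)=\Sg(b)\Big(2\sqrt{X-b^2}-\sum_{(\chi,k,\rho)\in\Z(\vartheta)}\m(\chi,b)J(b;k,\rho)\Big)+E(b).
\end{equation}

\begin{theorem}[Quasi-explicit formula]\label{explicit}
For each $\eps>0$ there are $\vartheta_0,c,C>0$ such that, for any $0\leq\vartheta\leq\vartheta_0$, all but $O_\eps(X^{1/4+\eps})$ integers $1\leq b\leq X^{1/2}$ satisfy
\[
|E(b)|\leq X^{1/2-c\vartheta}(\log X)^C.
\]
\end{theorem}

Taking $\vartheta$ to be a large multiple of $\log\LL/\LL$ gives a formula with $\LL^{O(1)}$ zeros, as in \cite[Theorem 3.3]{M}. Taking $\vartheta=\vartheta_0$ gives a power saving.

Until the end of Section \ref{explicitsection} we fix $0<\eps<1/100$ and put
\[
K:=X^{1/4+\eps},\qquad\eta:=\eps^2/2000.
\]

\subsection{Reduction to spread sequences}
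\begin{definition}
A sequence $\lambda$ is \emph{spread} if it is supported on $[1,2X^{1/2}]$ and
\[
|\lambda_n|\leq\frac1K\quad\text{for all }n,\qquad s_e:=\sum_{e\mid n}|\lambda_n|\leq e^{-\eps}\quad\text{for all }e\geq1.
\]
\end{definition}
A spread sequence has $\sum_n|\lambda_n|\leq1$ and hence $\sum_es_e\lea1$. It stays spread when we pass to $\lambda^{(e)}$ or multiply by a function bounded by $1$.

\begin{prop}\label{block}
There are $\vartheta_0,C>0$ with the following property. Let $q$ be a positive integer, and suppose that $qY\leq X^{1/2}$ and $H:=YX^{-\eta}\geq K/2$. Let $\lambda$ be spread and supported on $[Y,Y+H]\cap[1,X^{1/2}/q]$. Then for $0\leq\vartheta\leq\vartheta_0$,
\[
\sum_n\lambda_nE(qn)\ll X^{1/2-\eps\vartheta}\LL^C.
\]
\end{prop}

\begin{proof}[Deduction of Theorem \ref{explicit}]
Suppose that $|E(b)|>X^{1/2-\eps\vartheta}\LL^{C+1}$ for at least $X^{1/4+2\eps}$ values of $b$. We can cover $[1,X^{1/2}]$ by $O(X^\eta\LL)$ intervals $[y,y(1+X^{-\eta})]$. One of them contains a set $B_1$ of at least $X^{1/4+3\eps/2}$ such values.

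Choose $q$ to maximize $q^\eps|B_1\cap q\ZZ|$, and let $B=\{n:qn\in B_1\}$ and $Y=y/q$. Since $q\leq X^{1/2}$, maximality gives
\[
|B|\geq q^{-\eps}|B_1|\geq K,\qquad|B\cap e\ZZ|\leq e^{-\eps}|B|\quad\text{for all }e.
\]
In particular $H\geq K-1$. Put $\lambda_n=|B|^{-1}|E(qn)|/E(qn)$ for $n\in B$, and $\lambda_n=0$ otherwise. This sequence is spread, and for large $X$ it contradicts Proposition \ref{block}. This proves the theorem with $2\eps$ in place of $\eps$.
\end{proof}

\subsection{Smoothing}
Let $W:\RR\to[0,1]$ be smooth, supported on $[X^{-\eta/2},1]$, equal to $1$ on $[2X^{-\eta/2},1-X^{-\eta/2}]$, and such that $W^{(j)}\ll_jX^{j\eta/2}$. Its total variation is $O(1)$, and its Mellin transform has $L^1$ norm $O(\LL)$ on the imaginary axis.

Fix $b\geq1$. The numbers $\Lambda(a^2+b^2)$ and $\Lambda_{\ZZ[i]}(a+ib)$ agree unless $a^2+b^2$ is a proper prime power. There are $\lea1$ values of $a$ for which $a^2+b^2$ is a square, and $O(X^{1/3})$ for which it is a higher power up to $X$. The real $x$ with $x^2+b^2\leq X$ and $W((x^2+b^2)/X)\neq1$ lie in $O(1)$ intervals of length $O(X^{1/2-\eta/4})$. Hence
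\begin{equation}\label{smoothing}
S(b)=\sum_a\Lambda_{\ZZ[i]}(a+ib)W\Big(\frac{a^2+b^2}X\Big)+O(X^{1/2-\eta/5}),
\end{equation}
and the error term also covers the proper prime powers. For any sequence $\nu$ we define
\[
\Sigma(\nu):=\sum_z\Lambda_{\ZZ[i]}(z)W(|z|^2/X)\nu_{\Im z/q}.
\]

\subsection{An approximation for $\lambda$}\label{modelsection}
Let $q,Y,H,\lambda$ be as in Proposition \ref{block}. Put $R:=X^{c_1/10}$, where $c_1=c_1(\eps)\in(0,\eta/2]$ is the constant of Proposition \ref{typeii}. That proposition and its proof do not involve $R$. Fix a smooth $\phi\geq0$, supported on $[0,1]$, with integral $1$, and define
\[
\lambda^\#_n:=\frac1H\phi\Big(\frac{n-Y}H\Big)\sum_{n'}\lambda_{n'}\sum_{r\leq R}c_r(n-n'),\qquad\lambda^\flat:=\lambda-\lambda^\#.
\]
Since $\lambda^\#_n\ll R^2/H$, we have $\sum_{e\mid n}|\lambda^\#_n|\ll R^2(1/e+1/H)$, and this sum vanishes for $e>2X^{1/2}$. Thus
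\begin{equation}\label{flatspread}
\lambda^\flat/(CR^2)\ \text{is spread and supported on }[Y,Y+H].
\end{equation}
Distinct fractions with denominators $d\leq X^{1/4}$ and $r\leq R$ differ by at least $X^{\eps/2}/H$. So Poisson summation gives
\begin{equation}\label{flatfourier}
\widehat{\lambda^\flat}(h/d)=\mathbf 1_{d>R}\,\widehat\lambda(h/d)+O(X^{-10})\qquad\text{for }d\leq X^{1/4},\ (h,d)=1.
\end{equation}

\section{Ratios to small moduli}\label{smallsection}
In Sections \ref{smallsection}--\ref{typeiisection}, characters are Dirichlet characters of $\ZZ$. For a finitely supported sequence $\nu$ and $a\in(\ZZ/d\ZZ)^\times$ let
\[
\R_d(a;\nu):=\sum_{n_2\equiv an_1\,(d)}\nu_{n_1}\overline{\nu_{n_2}}.
\]
For a function $G$ on $(\ZZ/d\ZZ)^\times$ we write $\|G\|_1=\sum_a^\ast|G(a)|$, and we write $\|G\|$ for its root mean square, so that $\|G\|_1\leq d\|G\|$. We put
\[
\E(\nu,T):=\sum_{t\leq T}\|\R_t(\cdot\,;\nu)\|.
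\]

\begin{prop}\label{small}
We have $\E(\lambda^\flat,X^{1/4})\ll X^{-c}$.
\end{prop}

We begin with two lemmas. The first will let us apply the proposition along multiples of an integer.

\begin{lemma}\label{dilate}
We have $\|\R_t(\cdot\,;\nu^{(e)})\|\leq\|\R_{et}(\cdot\,;\nu)\|$. In particular,
\[
\E(\nu^{(e)},T)\leq\E(\nu,eT),\qquad\Big|\sum_{e\mid n}\nu_n\Big|^2\leq\E(\nu,e).
\]
\end{lemma}
\begin{proof}
With $u(x)=\sum_{n\equiv x\,(d)}\nu_n$ we have
\[
\frac1{\varphi(d)}\sums_{a\,(d)}\R_d(a;\nu)\chi(a)=\sum_{x\,(d)}\Big|\frac1{\varphi(d)}\sums_{a\,(d)}\overline\chi(a)u(ax)\Big|^2\geq0.
\]
So $\R_d$ always has non-negative Fourier coefficients. If $a$ is a unit and $n_2\equiv an_1\ (et)$, then $e$ divides both or neither of $n_1,n_2$. Hence
\[
\R_{et}(a;\nu)=\R_t(a;\nu^{(e)})+\R_{et}(a;\nu\mathbf 1_{e\nmid n}),
\]
and the first claim follows by Parseval. The last inequality is the case $t=1$.
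\end{proof}

\begin{lemma}\label{onechar}
Let $\nu$ be spread and $R^{1/3}\leq F\leq X^{1/4}$. Then
\[
\theta:=\frac1F\sum_{f\sim F}\ \mathop{\mathrm{max}^\ast}_{\chi\,(f)}|\nu(\chi)|\ll X^{-c},
\]
where moduli with no primitive character are omitted.
\end{lemma}
\begin{proof}
Let $\chi_f$ attain the maximum. Let $j=\lceil2/\eps\rceil$, and let $h$ be least with $F^h\geq X^{j/4}$. Then $h\ll1$ and $F^h\leq X^{j/4+1}$. The $j$-fold Dirichlet convolution $\omega$ of $|\nu|$ has total mass at most $1$ and satisfies $\omega_n\lea K^{-j}$. By H\"older's inequality there are $u_f$ with $|u_f|=1$ such that
\[
\theta^j\ll\frac1F\sum_{f\sim F}u_f\,\nu(\chi_f)^j\leq\sum_n\omega_n\Big|\frac1F\sum_{f\sim F}u_f\chi_f(n)\Big|.
\]
A second application gives
\[
\theta^{2hj}\lea K^{-j}\sum_{n\leq2^jX^{j/2}}\Big|\frac1F\sum_{f\sim F}u_f\chi_f(n)\Big|^{2h}.
\]
Expand the power. Since the $\chi_f$ are primitive, the product of the characters attached to $f_1,\dots,f_{2h}$ can be principal only if $f_1\cdots f_{2h}$ is square-full. This happens for $\lea F^h$ tuples. For the other tuples the sum over $n$ is $\lea F^h$ by P\'olya--Vinogradov. Therefore
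\[
\theta^{2hj}\lea K^{-j}\big(X^{j/2}F^{-h}+F^h\big)\ll X^{1-\eps j}\leq X^{-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
Detecting the congruence by additive characters gives
\[
\R_t(a;\nu)=\frac1t\sum_{d\mid t}\K_d(a;\nu),\qquad\K_d(a;\nu):=\sums_{h\,(d)}\widehat\nu(ah/d)\overline{\widehat\nu(h/d)}.
\]
By \eqref{flatfourier} it suffices to bound $\sum_{R<d\leq X^{1/4}}\|\K_d(\cdot\,;\lambda)\|/d$. The Fourier coefficients of $\K_d(\cdot\,;\lambda)$ are
\begin{equation}\label{Kcoef}
\frac1{\varphi(d)}\Big|\sums_{h\,(d)}\overline\chi(h)\widehat\lambda(h/d)\Big|^2.
\end{equation}
So $\|\K_d\|^{1/2}$ is an $\ell^4$ norm of linear forms in $\lambda$. By the triangle inequality we may split $\lambda$ according to $e=(n,d)$, at the cost of a factor $\lea1$.

Write $d=ed'$. For the piece with $(n,d)=e$, the quantity \eqref{Kcoef} vanishes unless the conductor $f$ of $\chi$ divides $d'$. In that case put $d'=f\ell$. The Gauss sum of $\chi$ modulo $d'$ is at most $f^{1/2}$ in absolute value, so \eqref{Kcoef} is at most
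\[
\frac{\varphi(d)f}{\varphi(d')^2}|\lambda^{e,\ell}(\chi^\ast)|^2,\qquad\lambda^{e,\ell}_n:=\lambda_{en}\mathbf 1_{(n,\ell)=1},
\]
where $\chi^\ast$ is the primitive character inducing $\chi$. Hence
\begin{equation}\label{efl}
\E(\lambda^\flat,X^{1/4})\lea X^{-1}+\sum_{R<ef\ell\leq X^{1/4}}\frac1{f\ell^2}\Big(\sums_{\chi\,(f)}|\lambda^{e,\ell}(\chi)|^4\Big)^{1/2}.
\end{equation}
By orthogonality, and the divisor bound for $n-n'$,
\begin{equation}\label{second}
\sum_{f\leq X^{1/4}}\frac1f\sums_{\chi\,(f)}|\lambda^{e,\ell}(\chi)|^2\leq\sum_{f\leq X^{1/4}}\sum_{n\equiv n'\,(f)}|\lambda_{en}\lambda_{en'}|\lea s_e(s_e+X^{-\eps}).
\end{equation}
Recall that $s_e\leq e^{-\eps}$ and $\sum_es_e\lea1$. For any $1\leq L\leq R^{1/3}$, the terms of \eqref{efl} with $e>L$ or $\ell>L$ therefore contribute $\lea L^{-\eps}$.

In the remaining terms $f>R^{1/3}$. There we bound the fourth moment by the second moment times the square of the maximum. By Cauchy--Schwarz, \eqref{second} and Lemma \ref{onechar}, each pair $(e,\ell)$ contributes $O(X^{-c}\ell^{-2})$. In all, \eqref{efl} is $\lea L^{-\eps}+LX^{-c}$, and we take $L$ to be a sufficiently small power of $X$.
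\end{proof}

\section{Type I information}
Our Type II range will be so wide that an elementary Type I estimate is enough.

\begin{prop}\label{typei}
For $\alpha_w\lea1$ and $j\in\{0,1\}$,
\[
\sum_{0<|w|^2\leq X^{1/4}}\alpha_w\sum_{w\mid z}(\log|z|^2)^jW(|z|^2/X)\lambda^\flat_{\Im z/q}\ll X^{1/2-c}.
\]
\end{prop}
\begin{proof}
Write $w=ew'$ with $w'$ primitive. Then $w\mid a+ib$ if and only if $e\mid b$ and $a$ lies in a certain class modulo $e|w'|^2$. So for $b=qn$ divisible by $e$, the sum over $a$ equals
\[
\frac{I(qn)}{e|w'|^2}+O(\LL),\qquad I(y):=\int(\log(x^2+y^2))^jW\Big(\frac{x^2+y^2}X\Big)dx.
\]
We have $I(y)\ll X^{1/2}\LL$ and $I'(y)\ll X^{\eta/2}\LL$. Since $qH\leq X^{1/2-\eta}$, it follows that $I(qn)=I(qY)+O(X^{1/2-\eta/2}\LL)$. The condition $e\mid qn$ means that $e'=e/(e,q)$ divides $n$. By \eqref{flatspread} the whole sum is therefore
\[
\lea R^2X^{1/2-\eta/2}+X^{1/2}\max_{e'\leq X^{1/8}}\Big|\sum_{e'\mid n}\lambda^\flat_n\Big|.
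\]
Now use $R\leq X^{\eta/20}$, Lemma \ref{dilate} and Proposition \ref{small}.
\end{proof}

\section{Type II information: preliminaries}
In this section $\nu$ is any spread sequence. Let $P:=X^{\eps/4}$, and let $\EE_p$ denote the average over the primes $p\sim P$.

\subsection{Independence from a further prime}
A \emph{test family modulo $d$} is a collection of functions $g_p:(\ZZ/d\ZZ)^\times\times(\ZZ/p\ZZ)^\times\to\CC$, one for each prime $p\sim P$, such that
\[
|g_p|\leq1,\qquad\sums_{y\,(p)}g_p(x,y)=0\quad\text{for every }x.
\]
We set $g_p(x,n_2/n_1)=0$ if $p\mid n_1n_2$. Define
\[
\Phi_d(\nu):=\max_{(g_p)}\sum_{(n_1n_2,d)=1}|\nu_{n_1}\nu_{n_2}|\,\big|\EE_p\,g_p(n_2/n_1,n_2/n_1)\big|,
\]
where the maximum is over all test families modulo $d$.

\begin{prop}\label{key}
We have $\displaystyle\sum_{d\leq X^{1/2}}\frac{\Phi_d(\nu)}d\ll X^{-c}$.
\end{prop}
\begin{proof}
We may assume that $\nu\geq0$. Let $\Psi(D)=\sum_{d\leq D}\Phi_d(\nu)/d$. For $1\leq D\leq X^{1/2}$, let $h\geq2$ be the least even integer with $DP^h\geq X^{1/2}$. Then $h\ll1$ and
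\begin{equation}\label{window}
X^{1/2}\leq DP^h\leq X^{1/2}P^2.
\end{equation}
We shall show that
\begin{equation}\label{recursion}
\Psi(D)^h\lea P^{-1}+\Psi(D/P).
\end{equation}
Since $\Psi(D)=0$ for $D<1$, the proposition follows from $O(1)$ applications of \eqref{recursion}.

For each $d$ choose a maximizing family $(g_{d,p})$, and put
\[
G_d(x;n_1,n_2):=|\EE_p\,g_{d,p}(x,n_2/n_1)|^h,\qquad x\in(\ZZ/d\ZZ)^\times.
\]
By H\"older's inequality,
\begin{equation}\label{holder}
\Psi(D)^h\lea\sum_{d\leq D}\frac1d\sum_{(n_1n_2,d)=1}\nu_{n_1}\nu_{n_2}G_d(n_2/n_1;n_1,n_2).
\end{equation}
Expand $G_d$ in characters of the variable $x$. Let $G_d^{\leq}$ be the part with conductors at most $D/P$, and $G_d^{>}$ the rest.

\emph{Small conductors.} For $e\mid d$, let $U_e$ be the kernel of the surjection $(\ZZ/d\ZZ)^\times\to(\ZZ/e\ZZ)^\times$, and let $\Pi_eG(x)$ be the average of $G(ux)$ over $u\in U_e$. The operator $\Pi_e$ keeps exactly the characters whose conductor divides $e$. By M\"obius inversion,
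\begin{equation}\label{lowpart}
G_d^{\leq}=\sum_{\substack{f\mid d\\ f\leq D/P}}\sum_{e\mid f}\mu(f/e)\Pi_eG_d,\qquad\text{so}\qquad|G_d^{\leq}|\leq\tau(d)\sum_{\substack{e\mid d\\ e\leq D/P}}\Pi_eG_d.
\end{equation}
Choose a lift $\iota(x)\in(\ZZ/d\ZZ)^\times$ of each $x\in(\ZZ/e\ZZ)^\times$. For each fixed $u\in U_e$, the functions $(x,y)\mapsto g_{d,p}(u\iota(x),y)$ form a test family modulo $e$. We lower the exponent $h$ to $1$ and relax $(n_1n_2,d)=1$ to $(n_1n_2,e)=1$. Averaging over $u$ then gives
\[
\sum_{(n_1n_2,d)=1}\nu_{n_1}\nu_{n_2}\Pi_eG_d(n_2/n_1;n_1,n_2)\leq\Phi_e(\nu).
\]
Thus $G_d^{\leq}$ contributes to \eqref{holder} an amount
\[
\lea\sum_{e\leq D/P}\Phi_e(\nu)\sum_{d\leq D,\ e\mid d}\frac1d\lea\Psi(D/P).
\]

\emph{Large conductors.} Expand the $h$th power. Then $G_d$ is the average over $p_1,\dots,p_h$ of
\[
\Theta(x,y_1,\dots,y_h)=\prod_{i\leq h/2}g_{d,p_i}(x,y_i)\prod_{i>h/2}\overline{g_{d,p_i}(x,y_i)},
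\]
evaluated at $y_i=n_2/n_1$. By the identity in \eqref{lowpart}, removing the small conductors increases the supremum norm by a factor $\lea1$. So the tuples with a repeated prime, or with a prime dividing $d$, contribute $\lea1/P$.

For the other tuples put $m=p_1\cdots p_h$, and view $\Theta$ as a function on $(\ZZ/dm\ZZ)^\times$. Its Fourier coefficients satisfy $\sum_\chi|\widehat\Theta(\chi)|^2\leq1$. Since $\Theta$ has mean zero in each $y_i$, they vanish unless $m$ divides the conductor of $\chi$. Hence the sum over $n_1,n_2$ of the large conductor part of $\Theta$ is
\[
\sum_\chi\widehat\Theta(\chi)|\nu(\chi)|^2\ll\Big(\sum_\chi|\nu(\chi)|^4\Big)^{1/2}.
\]
Here $\chi$ runs over the characters modulo $dm$ of conductor $fm$, with $f\mid d$ and $f>D/P$.

Write $d=f\ell$, so that $1/d\leq P/(D\ell)$. Each $m$ has weight $\lea P^{-h}$, and each conductor arises from $\lea1$ pairs $(f,m)$. By Cauchy--Schwarz, the square of the contribution of these tuples to \eqref{holder} is
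\[
\lea\frac{P}{DP^h}\sum_{\ell\leq P}\frac1\ell\sum_{f'\leq D(2P)^h}\ \sums_{\chi\,(f')}\Big|\sum_{(n,\ell)=1}\nu_n\chi(n)\Big|^4.
\]
The square of the inner sum has length at most $4X$, and the sum of the squares of its coefficients is $\lea(\sum_n\nu_n^2)^2\leq K^{-2}$. By Lemma \ref{largesieve} and \eqref{window}, the last display is
\[
\lea\frac P{DP^h}\cdot\frac{(DP^h)^2+X}{K^2}\ll\frac{P^3X^{1/2}}{K^2}=P^{-5}.
\]
This proves \eqref{recursion}.
\end{proof}

\subsection{Removing a prime from the modulus}
\begin{lemma}\label{strip}
Write $\R_d=\R_d(\cdot\,;\nu)$. There are $\Delta_{d,p}\geq0$ such that
\[
\|\R_{dp}\|_1\leq\|\R_d\|_1+\Delta_{d,p},\qquad\sum_{d\leq X^{1/2}}\frac1d\,\EE_p\,\Delta_{d,p}\ll X^{-c}.
\]
\end{lemma}
\begin{proof}
The first inequality holds with
\[
\Delta_{d,p}:=\sums_{a\,(dp)}\Big|\R_{dp}(a)-\frac{\varphi(d)}{\varphi(dp)}\R_d(a)\Big|.
\]
The congruence $n_2\equiv an_1\ (m)$ has no solution in units $a$ unless $(n_1,m)=(n_2,m)$, and then it has at most $(n_1,m)$ solutions. So one pair $(n_1,n_2)$ contributes at most $2|\nu_{n_1}\nu_{n_2}|(n_1,d)(n_1,n_2,p)$ to $\Delta_{d,p}$. By \eqref{gcd}, the terms with $p\mid(n_1,n_2)$ contribute in total
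\[
\lea\EE_p\,ps_p^2\lea P^{-\eps}\sum_ps_p\lea P^{-\eps}.
\]
The other terms with $p\mid dn_1n_2$ contribute $\lea1/P$, since $dn_1n_2$ has $O(1)$ prime factors $p\sim P$.

Split the remaining terms according to $e=(n_1,d)=(n_2,d)$, and write $d=ed'$. For given $e$, their contribution to $\R_{dp}(a)-\R_d(a)/(p-1)$ is
\[
\sum_{(n_1n_2,d'p)=1}\nu_{en_1}\overline{\nu_{en_2}}\,\mathbf 1_{n_2/n_1\equiv x\,(d')}\Big(\mathbf 1_{n_2/n_1\equiv y\,(p)}-\frac1{p-1}\Big),
\]
where $x,y$ are the classes of $a$ modulo $d'$ and $p$. Each pair $(x,y)$ comes from at most $e$ values of $a$.

Remove the absolute value by a factor $\omega_p(x,y)$ of modulus $1$. Let $2g_p$ be $\omega_p$ minus its mean over $y$, and let $g_p=0$ if $p\mid d$. This is a test family modulo $d'$. Summing over $x,y$ and averaging over $p$, we find that these terms contribute at most $2e\Phi_{d'}(\nu^{(e)})$ to $\EE_p\Delta_{d,p}$. By Proposition \ref{key} and the trivial bound $\Phi_{d'}(\nu^{(e)})\leq s_e^2$, their total is
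\[
\ll\sum_e\sum_{d'\leq X^{1/2}}\frac{\Phi_{d'}(\nu^{(e)})}{d'}\lea\sum_e\min(X^{-c},s_e^2)\leq X^{-c/2}\sum_es_e\lea X^{-c/2}.\qedhere
\]
\end{proof}

\section{Type II information}\label{typeiisection}
\begin{prop}\label{typeii}
There is $c_1=c_1(\eps)\in(0,\eta/2]$ with the following property. Let $\nu$ be spread and supported on an interval $[Y,Y(1+X^{-\eta})]$, and let $q$ be a positive integer. Let $M,N\geq X^{1/4-\eps/2}$ with $MN\leq X$. Let $\alpha_w,\beta_z$ be bounded by $1$ and supported on primitive $w,z$ with $|w|^2\sim M$ and $|z|^2\sim N$. Then
\[
\Big|\sum_{w,z}\alpha_w\beta_z\nu_{\det(w,z)/q}\Big|^2\lea MN\big(X^{-c_1}+\E(\nu,X^{1/4-\eps/8})\big).
\]
\end{prop}

The proof occupies the next three subsections. Since $\det(w,z)=\det(z,-w)$, we may assume that $N\leq M$, so $N\leq X^{1/2}$. Put $Z=(MN)^{1/2}$. We may assume that $qY\leq2Z$, as otherwise the sum is empty.

\subsection{Cauchy--Schwarz}
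Let $j\geq0$ be the largest integer with $P^j\leq NX^{-1/4+\eps/2}$. Then $j\ll1$ and
\begin{equation}\label{jchoice}
N/P^j<X^{1/4-\eps/4}.
\end{equation}
Let $\EE_m$ denote the average over $m=p_1\cdots p_j$, where the $p_i\sim P$ run independently over primes. Each $m$ has weight $\lea P^{-j}$.

For a given primitive $w$, only those $z$ in the class of $w$ modulo $q$ contribute. This class splits into $O(P^j)$ classes modulo $qm$. We apply Cauchy--Schwarz to $w$ and to these classes, and then extend the sums to all classes modulo $qm$ and all $w\in\ZZ[i]$. The square in Proposition \ref{typeii} is then $O(MU)$, where
\[
U:=P^j\,\EE_m\sum_{qm\mid\det(z_1,z_2)}\beta_{z_1}\overline{\beta_{z_2}}\sum_wF(w)\nu_{\det(w,z_1)/q}\overline{\nu_{\det(w,z_2)/q}}.
\]
Here $F:\CC\to[0,1]$ equals $1$ for $|w|^2\sim M$, is supported on $M/2\leq|w|^2\leq3M$, and has Lipschitz constant $O(M^{-1/2})$.

Write $\det(z_1,z_2)=qd$ and $\det(w,z_i)=qn_i$. If $d=0$, then $z_2=\pm z_1$, and the sign is $+$ because $n_1,n_2>0$. By \eqref{detcount} these terms contribute
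\[
\lea P^jZ\sum_n|\nu_n|^2\leq P^jX^{1/2}/K\leq NX^{-\eps/2}.
\]

\subsection{The off-diagonal terms}
For $d\neq0$, the two equations $\det(w,z_i)=qn_i$ are equivalent to
\begin{equation}\label{wformula}
dw=n_2z_1-n_1z_2.
\end{equation}
By the support of $F$ we may therefore impose $|d|\leq CD_0$, where
\[
D_0:=Y(N/M)^{1/2}=NY/Z\ll N.
\]
Let $a\in(\ZZ/qd\ZZ)^\times$ satisfy $z_2\equiv az_1\ (qd)$. The number $w$ defined by \eqref{wformula} is a Gaussian integer precisely when $n_2\equiv an_1\ (d)$. For given $n_1,n_2,d$ this leaves at most $q\,(n_1,d)$ values of $a$.

The vectors $(\Re z_1,\Re z_2)$ and $(\Im z_1,\Im z_2)$ form a basis of the lattice
\[
\{(u_1,u_2)\in\ZZ^2:u_2\equiv au_1\ (qd)\},
\]
which has covolume $q|d|$. By Lemma \ref{bases},
\begin{equation}\label{count}
\text{each pair $(d,a)$ arises from $O(N/(q|d|))$ pairs $(z_1,z_2)$.}
\end{equation}
Suppose that $n_1,n_2$ are also given and that $F(w)\neq0$. The map $(u_1,u_2)\mapsto(u_1,(n_2u_1-n_1u_2)/d)$ sends this lattice to one of covolume $qn_1$, and it sends the basis to $(\Re z_1,\Re w)$, $(\Im z_1,\Im w)$. So Lemma \ref{bases} also bounds the number of pairs $(z_1,z_2)$ by $O(Z/(qY))$.

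We have $P^j\EE_m\mathbf 1_{m\mid d}\lea1$. By the second count and \eqref{gcd}, the terms with $0<|d|\leq D_0X^{-\eta/2}$ contribute
\[
\lea\sum_{n_1,n_2}|\nu_{n_1}\nu_{n_2}|\sum_{1\leq d\leq D_0X^{-\eta/2}}(n_1,d)\frac ZY\lea NX^{-\eta/2}.
\]
In the other terms, \eqref{wformula} and $|n_i-Y|\leq YX^{-\eta}$ give
\[
F(w)=F(Y(z_1-z_2)/d)+O(X^{-\eta/2}).
\]
By \eqref{count} and \eqref{gcd}, the error term again contributes $\lea NX^{-\eta/2}$. The main term does not depend on $n_1,n_2$, so the sum over these variables is $\R_{|d|}(a;\nu)$. We apply \eqref{count} once more and write $|d|=mt$. This gives
\begin{equation}\label{Ubound}
U\lea NX^{-\eta/2}+N\,\EE_m\sum_{t\leq T}\frac{\|\R_{mt}\|_1}t,\qquad T:=CN/P^j.
\end{equation}

\subsection{Removing the auxiliary primes}
By Lemma \ref{strip},
\[
\|\R_{mt}\|_1\leq\|\R_t\|_1+\sum_{i=1}^j\Delta_{p_1\cdots p_{i-1}t,\,p_i}.
\]
Each modulus $d=p_1\cdots p_{i-1}t$ is $O(N/P)$, hence at most $X^{1/2}$. When we average over $p_1,\dots,p_{i-1}$ and sum over $t$ with weight $1/t$, a given $d$ receives weight $\lea1/d$. So the terms $\Delta$ contribute $\lea NX^{-c}$ to \eqref{Ubound}. Finally, $\sum_{t\leq T}\|\R_t\|_1/t\leq\E(\nu,T)$, and $T\leq X^{1/4-\eps/8}$ by \eqref{jchoice}. This proves Proposition \ref{typeii}. \qed

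\subsection{Application to $\lambda^\flat$}
We return to the notation of Section \ref{modelsection}.

\begin{prop}\label{flatii}
Let $M,N\geq X^{1/4}$, $MN\leq X$ and $\alpha_w,\beta_z\lea1$. Then
\[
\sum_{|w|^2\sim M}\sum_{|z|^2\sim N}\alpha_w\beta_z\lambda^\flat_{\det(w,z)/q}\ll X^{1/2-c}.
\]
\end{prop}
\begin{proof}
Write $w=e_1w'$ and $z=e_2z'$ with $w',z'$ primitive, and let $e=e_1e_2$. Then $e$ divides both coordinates of $\overline wz$. By \eqref{flatspread} and the divisor bound, the terms with $e>X^\eta$ contribute
\[
\lea\sum_n|\lambda^\flat_n|\sum_{e\mid qn,\ e>X^\eta}\Big(\frac{X^{1/2}}e+1\Big)\lea R^2X^{1/2-\eta}.
\]
For $e\leq X^\eta$, put $e'=e/(e,q)$ and $q'=q/(e,q)$. Then
\[
\lambda^\flat_{\det(w,z)/q}=(\lambda^\flat)^{(e')}_{\det(w',z')/q'}.
\]
We apply Proposition \ref{typeii} to $(\lambda^\flat)^{(e')}/(CR^2)$, with modulus $q'$ and lengths $M/e_1^2$ and $N/e_2^2$. By Lemma \ref{dilate}, each pair $(e_1,e_2)$ contributes
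\[
\lea\frac{X^{1/2}}{e_1e_2}\Big(R^2X^{-c_1/2}+\E(\lambda^\flat,X^{1/4})^{1/2}\Big).
\]
Since $R=X^{c_1/10}$, the result follows from Proposition \ref{small}.
\end{proof}

\section{Proof of Theorem \ref{explicit}}\label{explicitsection}
It remains to prove Proposition \ref{block}.

\subsection{Replacing $\lambda$ by $\lambda^\#$}
On ideals of norm greater than $X^{1/4}$, Vaughan's identity reads
\[
\Lambda_{\ZZ[i]}=\mu_{\leq}*\log\N-\mu_{\leq}*\Lambda_{\leq}*1+\mu_{>}*\Lambda_{>}*1,
\]
where the subscripts restrict $\mu$ and $\Lambda_{\ZZ[i]}$ to norms at most, or greater than, $X^{1/4}$. Insert it into $\Sigma(\lambda^\flat)$. Proposition \ref{typei} covers the first term. It also covers the part of the second term in which $\mu_{\leq}*\Lambda_{\leq}$ is evaluated at an ideal of norm at most $X^{1/4}$.

Everything else is a bilinear form in two variables of norm greater than $X^{1/4}$. We write the product as $\overline wz$, split into dyadic ranges, remove $W$ by Mellin inversion, and apply Proposition \ref{flatii}. Thus $\Sigma(\lambda^\flat)\ll X^{1/2-c}$, and by \eqref{smoothing},
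\begin{equation}\label{transfer}
\sum_n\lambda_nS(qn)=\Sigma(\lambda^\#)+O(X^{1/2-c}).
\end{equation}

\subsection{Expansion into zeros}
Let $\mathcal V=\{v\geq1:v/(v,q)\leq R\}$. Each $v\in\mathcal V$ divides $qr$ for some $r\leq R$, so $|\mathcal V|\lea R$. For any integer $h$,
\[
q\mathbf 1_{q\mid h}\sum_{r\leq R}c_r(h/q)=\sum_{v\in\mathcal V}c_v(h),
\]
since both sides are the sum of $\ee(\theta h)$ over the $\theta\in\QQ/\ZZ$ for which $q\theta$ has order at most $R$. Hence $\Sigma(\lambda^\#)=\sum_n\lambda_n\mathcal M(qn)$, where
\begin{gather*}
\mathcal M(b):=\sum_z\Lambda_{\ZZ[i]}(z)g(z)\sum_{v\in\mathcal V}c_v(\Im z-b),\\
g(z):=W\Big(\frac{|z|^2}X\Big)\frac1{qH}\phi\Big(\frac{\Im z-qY}{qH}\Big).
\end{gather*}

Let $b=qn$ with $\lambda_n\neq0$, and put $C(\chi,b)=\sum_{v\in\mathcal V}C_v(\chi,b)$. By Lemma \ref{local}, this is $O(\LL)$ and is supported on $\X:=\bigcup_{r\leq R}\X(q,r)$. For $z$ coprime to $v$ we have $c_v(\Im z-b)=\sum_\chi C_v(\chi,b)\chi(z)$. Only $\lea1$ relevant prime powers $z$ are not coprime to $v$, and for them both sides are $\lea qR^2$. Since $g\ll1/(qH)$, we obtain
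\[
\mathcal M(b)=\sum_{\chi\in\X}C(\chi,b)\sum_z\Lambda_{\ZZ[i]}(z)\chi(z)g(z)+O(1).
\]
Define
\[
I(k,s):=\iint g(x+iy)\overline{\xi_k}(x+iy)(x^2+y^2)^{s-1}dx\,dy.
\]
For $-1\leq\Re s\leq1$ we have
\begin{equation}\label{Ibound}
I(k,s)\ll X^{1/2}X^{-(1-\eta/2)(1-\Re s)}.
\end{equation}
Each derivative of $g$ with respect to $\arg z$ costs a factor $O(X^{1/2}/(qH))$, and each derivative with respect to $\log|z|$ costs $O(X^\eta)$. By repeated integration by parts, $I(k,s)$ is negligible and rapidly decaying outside
\[
|k|\leq k_0:=X^{1/2+\eta}/(qH),\qquad|\Im s|\leq T_0:=X^{2\eta}.
\]
Note that $T_0\leq k_0\leq X$. Let $\F$ be the set of Hecke characters $\chi\xi_k$ with $\chi\in\X$ and $|k|\leq k_0$. Since $H\geq K/2$, we have $|\F|T_0\leq X^{1/4-\eps/2}$.

Write $g(z)=\sum_kg_k(|z|^2)\xi_k(z)$. The Mellin transform of $g_k$ is $I(k,s)/\pi$. The sum over the four generators of an ideal gives a factor $4$ if $\chi\xi_k(i)=1$, and $0$ otherwise. We express the sum over ideals through $-L'/L(s,\chi\xi_k)$ and move the line of integration to $\Re s=-1/4$. By \eqref{Ibound}, the new integrals and any trivial zeros at $s=0$ contribute $O(1)$ in total. Thus
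\begin{equation}\label{Mzeros}
\mathcal M(b)=\frac4\pi\Big(C(1,b)I(0,1)-\sum_{\chi\xi_k\in\F}C(\chi,b)\sum_{|\gamma|\leq T_0}I(k,\rho)\Big)+O(1).
\end{equation}

\subsection{Zeros with $\beta\leq1-\vartheta$}
We apply Lemma \ref{density} with $T=T_0$, $\kappa=\eps/10$ and $Q=X^{1/4-\eps/2}$. This is allowed, since $[f_\chi,f_{\chi'}]\leq qR^2$ on $\X$ and $qR^2(2k_0+T_0)\leq Q$. Also $Q^{4+10\kappa}\leq X^{1-7\eps/4}$.

For $\sigma\geq1-\eps/40$ we use part (a). For $1/2\leq\sigma<1-\eps/40$ we sum part (b) over $r\leq R$. This loses a factor $\lea R^3T_0^2\leq X^{5\eta}$, and $6\eta\leq(1-\sigma)\eps/4$ by the choice of $\eta$. For $\sigma<1/2$ we use that there are at most $X^{1/4}$ zeros altogether. In all cases
\[
N(\sigma)\ll\LL^CX^{(1-3\eps/2)(1-\sigma)}.
\]
By \eqref{Ibound}, the zeros with $\beta\leq1-\vartheta$ contribute $O(X^{1/2-\eps\vartheta}\LL^C)$ to \eqref{Mzeros}.

The remaining zeros belong to $\Z(\vartheta)$. We may extend the sum to all of $\Z(\vartheta)$, since in each added term either $C(\chi,b)=0$ or $I(k,\rho)$ is negligible.

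\subsection{The remaining terms}
Let $(\chi,k,\rho)$ be either a member of $\Z(\vartheta)$ or the triple $(1,0,1)$. We claim that
\begin{equation}\label{oneterm}
\sum_n|\lambda_n|\Big|\frac4\pi C(\chi,qn)I(k,\rho)-\Sg(qn)\m(\chi,qn)J(qn;k,\rho)\Big|\ll X^{1/2-c}.
\end{equation}

Consider first the integrals. Let $J_W(y)$ be the integral $J(y;k,\rho)$ with the weight $W((x^2+y^2)/X)$ inserted. Then $J_W(qn)=J(qn;k,\rho)+O(X^{1/2-\eta/4})$, and $I(k,\rho)$ is an average of $J_W(y)$ over $y\in[qY,q(Y+H)]$. Put $V=1+|\gamma|+|k|qYX^{-1/2}$. Differentiating under the integral gives $J_W'(y)\ll X^{\eta/2}(1+|k|+|\gamma|)$. So $J_W$ varies by $O(X^{1/2-\eta/2}V)$ on this interval. On the other hand, $J_W(y)\ll X^{1/2}V^{-1/2}$ there, by Lemma \ref{osc}. Taking the better of the two bounds, we get
\[
I(k,\rho)=J(qn;k,\rho)+O(X^{1/2-\eta/6}).
\]

Now consider the arithmetic factors. By \eqref{localsum} it suffices to bound the average of $\sum_{v\notin\mathcal V}|C_v(\chi,qn)|$. Let $f=f_\chi$ and $f_1=f/(f,q)$. If $v=f\ell\notin\mathcal V$, then $f_1\ell>R$. So if $f_1\leq R^{1/2}$, the sum is $\lea R^{-1/4}$ by Lemma \ref{local}. If $f_1>R^{1/2}$, we use $(f,qn)/f=(f_1,n)/f_1$ and the fact that $\lambda$ is spread:
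\[
\sum_n|\lambda_n|\sum_v|C_v(\chi,qn)|\ll\LL\sum_{e\mid f_1}e^{-\eps}\Big(\frac e{f_1}\Big)^{1/2}\lea R^{-\eps/2}.
\]
The integrals are $O(X^{1/2})$ and the arithmetic factors are $O(\LL)$, so \eqref{oneterm} follows.

Combining \eqref{transfer}, \eqref{Mzeros}, \eqref{oneterm} and \eqref{zerocount}, we conclude that
\[
\sum_n\lambda_nE(qn)\ll\big(X^{1/2-\eps\vartheta}+X^{1/2-c+13\vartheta}\big)\LL^C.
\]
Proposition \ref{block} follows with $\vartheta_0=\min(1/400,c/14)$. \qed

\section{Proofs of Theorems \ref{asymp}, \ref{individual} and \ref{zerofreethm}}\label{asympsection}
Apply Theorem \ref{explicit} with $\vartheta=C_1\log\LL/\LL$, where $C_1=C_1(\eps,A)$ is so large that the bound for $|E(b)|$ is at most $X^{1/2}\LL^{-A}$. By \eqref{zerocount}, $|\Z(\vartheta)|\leq\LL^{C_2}$ for some $C_2=C_2(\eps,A)$. Put $C_3=2(A+C_2+1)$ and
\[
\mathcal Q:=\{f_\chi/e:\ (\chi,k,\rho)\in\Z(\vartheta),\ e\mid f_\chi,\ e\leq\LL^{C_3}\}.
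\]
Then $|\mathcal Q|\leq\LL^{C_2+C_3}$. By Lemma \ref{zfr}, every $f_\chi$ occurring here exceeds any fixed power of $\LL$ when $X$ is large. The same is therefore true of the elements of $\mathcal Q$.

If $b$ has no divisor in $\mathcal Q$, then $f_\chi/(f_\chi,b)>\LL^{C_3}$ for every member of $\Z(\vartheta)$. By \eqref{localsum}, the zeros contribute $O(X^{1/2}\LL^{1+C_2-C_3/2})=O(X^{1/2}\LL^{-A})$ to \eqref{formula}. This proves Theorem \ref{individual}.

For Theorem \ref{asymp}, use Theorem \ref{individual} with $\eps/2$ in place of $\eps$. If the constant in \eqref{nonconc} is at least $A+1+C_2+C_3$, then the exceptional $b$ and the multiples of elements of $\mathcal Q$ together have weight $O(\LL^{-A-1}\sum_b|\lambda_b|)$. For these $b$ we bound $S(b)$ and the main term by $O(X^{1/2}\LL)$. For the others we use \eqref{HL}.

Under the first hypothesis of Theorem \ref{zerofreethm}, $\Z(\vartheta)$ and $\mathcal Q$ are empty, so \eqref{nonconc} is not needed. Under the second, $\Z(\vartheta)$ is empty for the fixed value $\vartheta=\min(\vartheta_0,1-\sigma_0)$, and Theorem \ref{explicit} gives the power saving. \qed

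\section{Proof of Theorem \ref{lower}}\label{lowersection}
Take $\vartheta$ and $\mathcal Q$ as in Section \ref{asympsection}, with $A=1$ and with $\eps/2$ in place of $\eps$. Remove from $B$ the exceptions in Theorem \ref{explicit}, and also the multiples of those $q\in\mathcal Q$ with $q\geq X^\delta$. If the constant $C$ in the hypothesis is large enough, this removes $O(|B|/\LL)$ elements. Since $1/\log\LL\ll\Sg(b)\ll\log\LL$, it suffices to prove that $S(b)\geq\Sg(b)\sqrt{X-b^2}$ for each remaining $b$. We split the zeros in \eqref{formula} into three groups.

If $f_\chi>X^{2\delta}$, then $f_\chi/(f_\chi,b)>\LL^{C_3}$, since otherwise $(f_\chi,b)$ would be an element of $\mathcal Q$ exceeding $X^\delta$. As before, these zeros contribute $O(X^{1/2}/\LL)$.

If $\max(|k|,|\gamma|)>X^{2\delta}$, then $J(b;k,\rho)\ll_\kappa X^{1/2-\delta}$ by Lemma \ref{osc}. These zeros are negligible.

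For the other zeros, $f_\chi,|k|,|\gamma|\leq X^{2\delta}$. Lemma \ref{zfr} and the absence of Siegel zeros give $\beta\leq1-c_0/(\delta\LL)$ for large $X$, with an absolute $c_0>0$. Let $\delta\leq1/(8C_0)$. By Lemma \ref{logfree}, only $O(X^{(1-\sigma)/4})$ of these zeros have $\beta\geq\sigma$. Since $x^2+b^2\geq X^{1/2}$, partial summation gives
\[
\sum_\rho(x^2+b^2)^{\beta-1}\leq\sum_\rho X^{(\beta-1)/2}\ll\exp\Big(-\frac{c_0}{4\delta}\Big),
\]
with an absolute implied constant. We choose $\delta$ so that the sum is at most $1/4$. As $|\m(\chi,b)|\leq1$, we obtain
\[
S(b)\geq\tfrac32\Sg(b)\sqrt{X-b^2}-O_{\eps,\kappa}(X^{1/2}/\LL)\geq\Sg(b)\sqrt{X-b^2}
\]
for large $X$. \qed

\end{document}
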